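\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\tu}{\tilde u}

\begin{document}

\title[The Euler--Maxwell system in exterior domains]
{Global existence for the 3-dimensional Euler--Maxwell system in exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

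\begin{abstract}
We study small, neutral, irrotational perturbations of a constant electron plasma which surrounds a nontrapping perfect conductor. No damping or symmetry is assumed. When there is no boundary, global existence is due to Germain and Masmoudi and to Ionescu and Pausader. We show that every shape of conductor has a critical size. Below it, all small solutions are global and scatter. Above it, the linearized system has time-periodic surface modes. Apart from a discrete set of sizes, we then obtain the same conclusion after correcting the data in a space whose dimension is the number of modes. The main step is an estimate for the space-time resonances which needs only slightly more than half a power of spatial weight, and which therefore survives reflection by the obstacle.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to construct global smooth solutions of the undamped Euler--Maxwell system for electrons outside a perfectly conducting body. For irrotational flows, this is a quadratic quasilinear system of Klein--Gordon type with two speeds. Its quadratic interactions have space-time resonances, and the boundary converts each type of wave into the other. We obtain an exterior domain version of the theorems of \cite{GM} and \cite{IP}.

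Let $\K\subset\R^3$ be the closure of a bounded open set with smooth boundary $\Gamma$, and suppose that $\Omega=\R^3\setminus\K$ is connected. Let $\nu$ be the unit normal pointing out of $\Omega$. We normalize the speed of light, the ion density and the plasma frequency to be $1$. The electron density $1+n$, the velocity $v$ and the fields $E,B$ then solve
\begin{equation}\label{main}
\begin{cases}
\partial_tn+\dv((1+n)v)=0,\qquad (t,x)\in\R_+\times\Omega,\\
\partial_tv+v\cdot\nabla v+\nabla h(n)=-E-v\times B,\\
\partial_tE-\curl B=(1+n)v,\qquad \partial_tB+\curl E=0,\\
v\cdot\nu=0,\quad \nu\times E=0\quad\text{on }\Gamma.
\end{cases}
\end{equation}
The enthalpy $h$ is smooth, with $h(0)=0$ and $h'(0)=c^2$ for some $c>0$. In these units $c$ is both the sound speed and the Debye length.

As in \cite{GM, IP}, we impose Gauss' law and irrotationality,
\begin{equation}\label{c1}
n=-\dv E,\qquad B=\curl v .
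\end{equation}
Thus $U=(n,v,E,B)$ is determined by $u=(v,E)$, and we pass freely between the two. We also require that each component $\Gamma_j$ of the boundary carries no net charge and no circulation:
\begin{equation}\label{c2}
\int_{\Gamma_j}E\cdot\nu=0,\qquad \text{the tangential part of $v|_\Gamma$ is a surface gradient.}
\end{equation}
We call $u_0$ \emph{admissible} if it is real, smooth up to $\Gamma$, has bounded support, satisfies \eqref{c2}, and is compatible to all orders. The last condition means that all time derivatives at $t=0$, computed from the equations, satisfy the boundary conditions. For example, all small real data in $C_0^\infty(\Omega)$ are admissible.

We take $\K$ to be \emph{nontrapping}. That is, the generalized billiard rays of Melrose and Sj\"ostrand which start in a ball leave it within a uniformly bounded time. Since the system has an intrinsic length, the size of $\K$ matters as well as its shape. A \emph{surface mode} is a nonzero finite energy solution $e^{-i\omega t}u(x)$, $-1<\omega<1$, of the linearization of \eqref{main}--\eqref{c2}. These are analogs of the surface plasmons of \cite{Ritchie}. We let $\Pi$ be the energy-orthogonal projection onto their span.

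Our main result is the following.

\begin{theorem}\label{thm1}
Let $\K_0$ be nontrapping. There are $\ell_*\in(0,\infty)$ and a set $\mathcal L\subset[\ell_*,\infty)$ without finite accumulation points so that the following holds for $\K=\ell\K_0$.

\emph{(i)} Let $\ell<\ell_*$ and $R_0>0$. Then $\Pi=0$, and there are $N$, $\e_0$ and $C$ with this property. If $u_0$ is admissible, vanishes for $|x|>R_0$, and satisfies
\begin{equation}\label{data}
\|u_0\|_{H^{N+1}(\Omega)}\le\e\le\e_0,
\end{equation}
then \eqref{main} has a unique solution $U\in C^\infty([0,\infty)\times\overline\Omega)$ with data $u_0$, and
\begin{equation}\label{concl}
\sup_{t\ge0}\|U(t)\|_{H^N}+\int_0^\infty\|U(t)\|_{W^{1,\infty}}\,dt\le C\e .
\end{equation}
Moreover, there is a solution $U_+$ of the linearized system on $\R^3$ with
\begin{equation}\label{scat}
\|U(t)-U_+(t)\|_{L^2(\Omega)}\le C\e\la t\ra^{-1/2}.
\end{equation}

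\emph{(ii)} Let $\ell>\ell_*$. Then $\Pi$ has finite rank $d>0$. If $\ell\notin\mathcal L$, there is a $d$-dimensional space $\mathcal E\subset C_0^\infty(\Omega;\R^6)$, and for each $R_0$ there are $N,\e_0,C$, with this property. For every $u_0$ as in \emph{(i)}, there is $e\in\mathcal E$ with $\|e\|_{H^{N+1}}\le C\e$ and $\|\Pi(u_0+e)\|\le C\e^2$ such that the solution with data $u_0+e$ is global and satisfies \eqref{concl} and \eqref{scat}.
\end{theorem}

Part (i) covers all sizes below the one at which linear decay breaks down. For $c\le1$, the critical size is comparable to the Debye length, with constants depending only on $\K_0$. We do not determine what happens when $\ell\in\mathcal L$, or when $\ell>\ell_*$ and the data are not corrected. The latter is a question of radiation damping in the spirit of \cite{SW}.

Small solutions of the Euler equations for a neutral gas can form singularities \cite{Sideris}. Guo \cite{Guo} found that the electric field prevents this for irrotational solutions of the Euler--Poisson system on $\R^3$, which has a single speed. With two speeds there are spheres of space-time resonances \cite{Germain}, and the classical normal form method fails. Global existence for Euler--Maxwell on $\R^3$ was proved in \cite{GM} for generic $c$ and in \cite{IP} for all $c$. See \cite{GIP} for two fluids, \cite{DIP} for two dimensions, and \cite{Deng} for general Klein--Gordon systems. These proofs are carried out on the Fourier side. The global results for plasma fluids with boundary and without symmetry that we know of, such as \cite{GS} and \cite{LLZ}, use relaxation or viscosity.

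Our argument follows the outline developed for wave equations in \cite{KSS} and \cite{MS}. Only time derivatives are commuted at the top order. Fewer rotations are used, and local energy decay, with a loss of derivatives, enters at the lowest order. The exterior and free problems are compared by cutoffs as in \cite{SS}. We also use the splitting of $\la x\ra^{-1}$ into the localized energy weights $\la x\ra^{-1/4}$ and $\la x\ra^{-3/4}$ from \cite{HM}; see also \cite{DZ}. The use of rotations to improve Klein--Gordon decay appears in \cite{Deng, DIP}.

Two further ingredients are needed. The first is local energy decay for the coupled linear system. We reduce this to the sharp acoustic and electromagnetic estimates of \cite{BSW} and \cite{OSWZ}, with a third of a power of the frequency to spare. The second is a treatment of the resonances which can accept the reflected wave as an input. We know little about that wave except that its source is compactly supported and lies in $\la t\ra^{-a}L^2_t$ for some $a$ just above $1/2$. We show that this is enough.

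The article is organized as follows. Section 2 contains the energy and localized energy estimates in $\Omega$, along with the construction of $\ell_*$. Section 3 contains the decay and resonance estimates on $\R^3$. Theorem \ref{thm1} is proved in Section 4.

We let $Z$ denote the translations $\partial_1,\partial_2,\partial_3$ and the rotations $\Theta=x_i\partial_j-x_j\partial_i$. Rotations act on vector fields as Lie derivatives. This changes them by constant matrices and makes them commute with the linearized equations. We write $Z^{\le m}f$ and $\partial^{\le m}f$ for the collections of such spatial derivatives of order at most $m$, and we set $\Omega_r=\Omega\cap\{|x|<r\}$. We fix $R$ so large that $\K$ and the supports of all data lie in $\{|x|<R-1-c\}$. We also fix a radial $\beta\in C_0^\infty(\{|x|<2R\})$ which equals $1$ for $|x|\le R$. Implicit constants may depend on $\K$, $h$, $R$ and the fixed exponents, but not on $\e$ or on time.

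\section{Energy estimates}

In this section we collect the estimates which involve the boundary.

\subsection{The linearized operator}
Give $L^2(\Omega;\mathbb C^{10})$ the norm $(c^2\|n\|_2^2+\|v\|_2^2+\|E\|_2^2+\|B\|_2^2)^{1/2}$, and let
\[AU=(-\dv v,\ -c^2\nabla n-E,\ \curl B+v,\ -\curl E)\]
on $D(A)=H^1\times H_0(\dv)\times H_0(\curl)\times H(\curl)$. This is the sum of the acoustic operator, the Maxwell operator and a constant antisymmetric matrix, so it is skew-adjoint. Let $\cH$ be the closed subspace defined by \eqref{c1} and \eqref{c2}, where surface gradients are elements of $\nabla_\Gamma H^{1/2}(\Gamma)$. Since $\cH$ contains the range of $A$, it reduces $A$. The restriction $\A$ is therefore skew-adjoint with domain $\cD=D(A)\cap\cH$. In terms of $u$,
\[\A(v,E)=\bigl(-(1-c^2\nabla\dv)E,\ (1+\curl^2)v\bigr),\qquad
\A^2=-(1+\cP),\]
where $\cP=\curl^2-c^2\nabla\dv$ is elliptic. We write $\cH_0,\cD_0,\A_0$ for the same objects on $\R^3$. The groups $e^{t\A}$ and $e^{t\A_0}$ propagate supports at speed at most $\max(1,c)$.

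The operator $\A$ is injective. Indeed, suppose that $\A u=0$. Then $E=-c^2\nabla n$, so $n$ is constant on each $\Gamma_j$, and integration by parts with \eqref{c2} gives $\|E\|_2^2=-c^2\|n\|_2^2$. Also $v=-\curl B$, and by \eqref{c2} we may write $v=v_0+\nabla\phi$ with $v_0\in H_0(\curl)$ and $\phi\in H^1$. As $v\cdot\nu=0$, we get $\|v\|_2^2=\la v,v_0\ra=-\|B\|_2^2$.

We recall the elliptic estimate
\[\|X\|_{H^s}\lesssim\|\dv X\|_{H^{s-1}}+\|\curl X\|_{H^{s-1}}+\|X\|_{H^{s-1}},\qquad s=1,2,\dots,\]
which holds if $X\cdot\nu=0$ or $X\times\nu=0$ on $\Gamma$; see \cite[Chapter 5]{Taylor}. Since \eqref{c2} implies $B\cdot\nu=0$, it yields
\begin{equation}\label{ell}
\|U\|_{H^s}\lesssim\|AU\|_{H^{s-1}}+\|U\|_{H^{s-1}},\qquad U\in\cD .
\end{equation}
A \emph{cutoff} is a function $\chi\in C_0^\infty(\R^3)$ which equals $1$ near $\K$. It acts on $\cH$ by multiplying $u$. This action preserves $\cH$ and $\cD$, and by \eqref{ell} it is compact from $\cD$ to $\cH$. We write $\chi\prec\chi'$ if $\chi'=1$ near $\supp\chi$.

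The constraints persist for smooth solutions of \eqref{main}. First, $n+\dv E$ and the fluxes in \eqref{c2} are constant in time. Next, $X=B-\curl v$ is divergence free and solves $\partial_tX=\curl(v\times X)$. This is a transport equation along a field tangent to $\Gamma$, so $X=0$. It follows that $\partial_tv=-E-\nabla(h(n)+|v|^2/2)$, which preserves the second condition in \eqref{c2}. Hence $u(t)\in\cD$ and
\begin{equation}\label{red}
\partial_tu=\A u+\cN(u),\qquad \cN(u)=\bigl(-\nabla(h(n)-c^2n+|v|^2/2),\ nv\bigr).
\end{equation}
Since $n=-\dv E$, every quadratic term contains a derivative. That is, there is a bilinear form $Q$ with constant coefficients such that
\begin{equation}\label{Q}
\cN(u)=Q(u,u)+O(|\nabla u|^2|\nabla^2u|),\qquad |Q(u,u')|\lesssim|\partial^{\le1}u|\,|\nabla\partial^{\le1}u'| .
\end{equation}

\subsection{Energy estimates on $\R_+\times\Omega$}

\begin{proposition}\label{energy}
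Fix $N\ge N_1\ge3$. Let $U$ be a smooth solution on $[0,\tau]$ with admissible data, and suppose that $t\mapsto\|Z^{\le1}U(t)\|_\infty$ has norm at most $1$ in both $L^1(0,\tau)$ and $L^\infty(0,\tau)$. If $\|U(0)\|_{H^N}$ is sufficiently small, then for $t\le\tau$
\begin{align}
\|U(t)\|_{H^N}&\lesssim\|U(0)\|_{H^N},\label{en1}\\
\|Z^{\le N_1}U(t)\|_2&\lesssim\|U(0)\|_{H^N}+\|U\|_{L^2([0,\tau];H^{N_1}(\Omega_{2R}))}.\label{en2}
\end{align}
\end{proposition}

\begin{proof}
By continuity we may assume that $\|U(t)\|_{H^N}$ is small. Write \eqref{main} as $\partial_tU=AU+\sum A_j(U)\partial_jU+b(U)$, with $A_j(0)=0$ and $b$ quadratic. The block matrix $S=\operatorname{diag}(h'(n),1+n,1,1)$ symmetrizes the principal part. Thus a solution of $\partial_tV=AV+\sum A_j(U)\partial_jV+F$ satisfies
\begin{equation}\label{flux}
\partial_t(V\cdot SV)=\dv\mathcal F+O(|\partial^{\le1}U||V|^2+|F||V|).
\end{equation}
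Here $\mathcal F$ is quadratic in $V$, and $\mathcal F\cdot\nu=0$ when $U$ and $V$ both satisfy the boundary conditions.

Let $V=\partial_t^kU$, or $V=Z^\alpha U$ with $|\alpha|=k$. After time derivatives are eliminated using the equation, $F$ is a sum of terms $g(U)Z^{\alpha_1}U\cdots Z^{\alpha_p}U$ with $p\ge2$, $|\alpha_i|\le k$ and $\sum|\alpha_i|\le k+1$. We extend $U$ across $\Gamma$ and use
\[\|Z^{\le j}f\|_{L^{2k/j}(\R^3)}\lesssim\|f\|_\infty^{1-j/k}\|Z^{\le k}f\|_2^{j/k}.\]
The usual proof of this Gagliardo--Nirenberg inequality by integration by parts applies because the fields $Z$ are divergence free. If $\sum|\alpha_i|\le k$, apply it to $U$. Otherwise at least two factors are differentiated, and we apply it to $ZU$ with $k-1$ in place of $k$. This gives $\|F\|_2\lesssim\|Z^{\le1}U\|_\infty\|Z^{\le k}U\|_2$. When $V=\partial_t^kU$, only translations occur here.

Now $\partial_t^kU\in\cD$, and $A\partial_t^kU-\partial_t^{k+1}U$ is $O(\|U\|_{H^N}^2)$ in $H^{N-k-1}$. Induction on $s$ in \eqref{ell} therefore shows that $\|U\|_{H^N}\approx\sum_{k\le N}\|\partial_t^kU\|_2$. So \eqref{en1} follows from \eqref{flux} and Gronwall's inequality.

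For \eqref{en2}, let $X(t)=\sum_{|\alpha|\le N_1}\int(1-\beta)^2Z^\alpha U\cdot SZ^\alpha U\,dx$. Then $X(0)=0$, and \eqref{flux} gives
\[X'\lesssim\|Z^{\le1}U\|_\infty\bigl(X+\|U\|_{H^N}^2\bigr)+\|U\|_{H^{N_1}(\Omega_{2R})}^2 .\]
We conclude by Gronwall's inequality and \eqref{en1}.
\end{proof}

\subsection{Resolvent estimates}
For $\operatorname{Im}\omega>0$, set $\cR(\omega)=(-i\omega-\A)^{-1}$, and let $k^2=\omega^2-1$ with $\operatorname{Im}k>0$. On $\R^3$ the resolvent is $\cR_0(\omega)=(\A_0-i\omega)(\cP-k^2)^{-1}$, and $(\cP-k^2)^{-1}$ has the kernel
\begin{equation}\label{kernel}
G_kI+k^{-2}\nabla\nabla^T(G_k-G_{k/c}),\qquad G_k(x)=\frac{e^{ik|x|}}{4\pi|x|}.
\end{equation}
This is entire in $k$, and at $k=0$ it is homogeneous of degree $-1$. Taking the divergence or the curl replaces $\cP$ by $-c^2\Delta$ or $-\Delta$. Consequently $\chi\cR_0\chi:\cH_0\to\cD_0$ extends holomorphically to the connected surface $\Sigma=\{(\omega,k):\omega^2=1+k^2\}$. For real $|\omega|\ge2$, this operator and its derivative are bounded by a fixed power of $|\omega|$. Real values of $\omega$ are always approached from the upper half plane.

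If $\chi\prec\chi'$, commuting $\A$ with $1-\chi'$ gives
\begin{equation}\label{out}
(1-\chi')\cR\chi=\cR_0[\A,\chi']\cR\chi,\qquad \chi\cR(1-\chi')=-\chi\cR[\A,\chi']\cR_0 .
\end{equation}
If $(\A+i\omega)u=0$ in $\Omega$ and $k\neq0$, we set $\phi=c^2k^{-2}n$ and $E_\perp=E-\nabla\phi$. Then
\begin{equation}\label{split}
\begin{gathered}
(c^2\Delta+k^2)\phi=0,\qquad \dv E_\perp=0,\qquad \curl^2E_\perp=k^2E_\perp,\\
i\omega v=E_\perp+\omega^2\nabla\phi,\qquad i\omega B=\curl E_\perp .
\end{gathered}
\end{equation}
We call $u$ \emph{outgoing} if $u=\cR_0(\omega)g$ for large $|x|$, with $g$ compactly supported. For real $k\ne0$, \eqref{kernel} then shows that $\phi$ and $E_\perp$ satisfy the Sommerfeld and Silver--M\"uller radiation conditions.

\begin{lemma}\label{mero}
The spectrum of $i\A$ in $(-1,1)$ consists of finitely many eigenvalues of finite multiplicity. The eigenfunctions decay exponentially, and $\Pi(C_0^\infty(\Omega))=\Pi\cH$. The family $\chi\cR\chi$ extends meromorphically to $\Sigma$ and has no real poles with $|\omega|>1$. If it has a pole at $\omega=\pm1$, then there is a nonzero $u\in\cD_{\rm loc}$ with $(\A+i\omega)u=0$ and $\partial^\alpha u=O(|x|^{-1-|\alpha|})$ at infinity.
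\end{lemma}

\begin{proof}
We use the parametrix of \cite{SZ}. Take $\chi_0\prec\chi_1\prec\chi_2\prec\chi$ and
\[\mathcal Q(\omega)=(1-\chi_0)\cR_0(\omega)(1-\chi_1)+\chi_2\cR(\omega_0)\chi_1 .\]
Then $(-i\omega-\A)\mathcal Q=I+K$, where
\[K=[\A,\chi_0]\cR_0(\omega)(1-\chi_1)-[\A,\chi_2]\cR(\omega_0)\chi_1-i(\omega-\omega_0)\chi_2\cR(\omega_0)\chi_1 .\]
The last term is compact. So are the first two, by interior regularity for $\cP-k^2$, since the commutators are supported away from the sources. If $\omega=\omega_0$ is far up the imaginary axis, those terms are also small, by finite speed of propagation and the formula $\cR(\omega)=\int_0^\infty e^{i\omega t}e^{t\A}dt$. The analytic Fredholm theorem now shows that $\cR=\mathcal Q(I+K)^{-1}$ is meromorphic across $(-1,1)$ with poles of finite rank. It also shows that $\cR\chi=\mathcal Q\chi(I+K\chi)^{-1}:\cH\to\cD_{\rm loc}$ is meromorphic on $\Sigma$.

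An eigenfunction with $|\omega|<1$ satisfies $(1-\chi)u=\cR_0[\A,\chi]u$, so it decays exponentially. A finite sum $u\neq0$ of eigenfunctions is real analytic, and thus cannot vanish on a nonempty open set $O\subset\Omega$. Nor can it be orthogonal in $\cH$ to $C_0^\infty(O)$. For this would mean that $\A u=0$ in $O$, hence in $\Omega$, while $\A$ is injective. It follows that each eigenvalue is a pole of $\chi\cR\chi$. So the eigenvalues cannot accumulate at $\pm1$, and $\Pi(C_0^\infty(\Omega))=\Pi\cH$.

At any real pole, the leading Laurent coefficient of $\cR\chi$ provides a nonzero $u\in\cD_{\rm loc}$ with $(\A+i\omega)u=0$. It is outgoing by \eqref{out}. For $\omega=\pm1$, \eqref{kernel} gives the stated decay. For $|\omega|>1$, let $\phi_\infty$ and $E_\infty$ be the far fields of $\phi$ and $E_\perp$. The boundary conditions and \eqref{split} give
\[0=\lim_{r\to\infty}\operatorname{Re}\int_{|x|=r}(c^2n\bar v+E\times\bar B)\cdot\frac xr
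=\frac{\omega k^3}{c}\|\phi_\infty\|_2^2+\frac k\omega\|E_\infty\|_2^2 .\]
Since $\omega k>0$, Rellich's lemma and analyticity imply $u=0$. So there is no such pole.
\end{proof}

We next identify the critical size.

\begin{lemma}\label{size}
There are $\ell_*$ and $\mathcal L$ as in Theorem \ref{thm1} so that, for $\K=\ell\K_0$, we have $\Pi=0$ if $\ell<\ell_*$ and $\Pi\ne0$ if $\ell>\ell_*$. If $\ell\notin\mathcal L$, then $\chi\cR\chi$ has no pole at $\pm1$.
\end{lemma}

\begin{proof}
Let $\cV$ be the space of $E\in L^6(\Omega)$ such that $\nabla E,\nabla\dv E\in L^2$, $\nu\times E=0$, and the fluxes in \eqref{c2} vanish. Elements of bounded support are dense. For such an element, with $n=-\dv E$, integration by parts gives
\[\|\A(0,E)\|_\cH^2-\|(0,E)\|_\cH^2
=c^4\|\nabla n\|_2^2+c^2\|n\|_2^2+\|\curl E\|_2^2+2c^2\operatorname{Re}\int_\Gamma n\,\bar E\cdot\nu .\]
Dilating to the exterior of $\K_0$ and dividing by $\ell$ turns this form into
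\[q_\ell(E)=\ell^{-2}c^4\|\nabla n\|_2^2+c^2\|n\|_2^2+\|\curl E\|_2^2+2c^2\operatorname{Re}\int_{\partial\K_0}n\,\bar E\cdot\nu .\]
Pair the equation $\A u=-i\omega u$ with $\A(0,E')$. We find that the electric field of a surface mode makes $q_\ell$ negative, and that a pole at $\pm1$ produces a nonzero element of the kernel of $q_\ell$ in $\cV$.

On $\cV$ we have $\|\nabla E\|_2\lesssim\|n\|_2+\|\curl E\|_2$. Indeed, integration by parts gives this up to the compact term $\|E\|_{L^2(\partial\K_0)}$, so it suffices to exclude fields with $\dv E=0$ and $\curl E=0$. The extension of such a field by zero is curl free. Hence $E=\nabla\phi$, where $\phi$ is harmonic, tends to a constant at infinity, and is locally constant on the boundary. As the fluxes vanish, Green's formula gives $E=0$.

The boundary term in $q_\ell$ is compact on $\cV$ and is $O(c^2\|\nabla n\|_2\|\nabla E\|_2)$. Thus $q_\ell$ is Fredholm for all $\ell$ and coercive for small $\ell$. By the analytic Fredholm theorem, the set $\mathcal L$ of those $\ell$ for which it has a kernel has no finite accumulation point. Put $\ell_*=\sup\{\ell:q_\ell\ge0\}$.

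If $\ell<\ell_*$ and $q_\ell(E)\le0$, monotonicity in $\ell$ forces $\nabla n=0$, and then $E=0$. So for these $\ell$ there are no surface modes, and $\ell\notin\mathcal L$. If $\ell>\ell_*$, then $\|\A u\|_\cH<\|u\|_\cH$ for some $u\in\cD$, so $\Pi\ne0$.

It remains to show that $\ell_*<\infty$. Choose a real smooth $\phi_0$ of bounded support which vanishes on $\partial\K_0$, such that $g=\partial_\nu\phi_0\not\equiv0$ has mean zero on each component. Extend $g$ smoothly, let $r$ be the distance to $\K_0$, and let $\zeta\in C_0^\infty(\R)$ equal $1$ near $0$. Take
\[E=\nabla\bigl(\phi_0+\tfrac12\kappa\,g\,r^2\zeta(r/r_0)\bigr).\]
The boundary integral is $-\kappa\|g\|_{L^2(\partial\K_0)}^2+O(1)$, while $\|n\|_2\to\|\Delta\phi_0\|_2$ as $r_0\to0$. Choosing $\kappa$ large, then $r_0$ small, and then $\ell$ large gives $q_\ell(E)<0$. The same bounds show that $\ell_*\approx c$ when $c\le1$.
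\end{proof}

At high frequency we use two known estimates for nontrapping obstacles and large real $|k|$. By \cite[Theorem 1.5]{BSW}, an outgoing $H^1_{\rm loc}$ solution of $(c^2\Delta+k^2)\phi=0$ in $\Omega$ satisfies
\begin{equation}\label{NtD}
\|\phi\|_{H^{1/2}(\Gamma)}\lesssim|k|^{2/3}\|\partial_\nu\phi\|_{H^{-1/2}(\Gamma)} .
\end{equation}
By \cite[Corollary 1.2]{OSWZ}, which builds on \cite{Yamamoto}, the following holds for $f_1,f_2\in L^2$ supported in a fixed ball. The outgoing solution of $\curl H+ikE'=f_1$, $\curl E'-ikH=f_2$, $\nu\times E'|_\Gamma=0$ satisfies
\begin{equation}\label{Max}
\|\chi E'\|_2+\|\chi H\|_2\lesssim\|f_1\|_2+\|f_2\|_2 .
\end{equation}
The nontrapping hypothesis is used only in the next lemma.

\begin{lemma}\label{high}
There is an integer $d_0$ such that, for every cutoff $\chi$ and all real $|\omega|\ge2$,
\[\|\chi\cR(\omega)\chi\|_{\cH\to\cH}+\|\partial_\omega(\chi\cR(\omega)\chi)\|_{\cH\to\cH}\lesssim|\omega|^{d_0}.\]
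\end{lemma}

\begin{proof}
By Lemma \ref{mero}, we may take $|\omega|$ large. Let $\|f\|_\cH=1$. Extend $\chi f$ to a compactly supported $\tilde f\in\cH_0=H(\curl)\times H(\dv)$ by reflecting the associated differential forms across $\Gamma$. Then $u^0=(v^0,E^0)=\cR_0\tilde f$ is $O(|\omega|^C)$ locally in $\cD_0$. The difference $u=\cR\chi f-u^0$ is outgoing and solves the homogeneous equation, so we may use \eqref{split}. On $\Gamma$,
\[\nu\times(E_\perp+\nabla\phi+E^0)=0,\qquad \nu\cdot(E_\perp+\omega^2\nabla\phi+i\omega v^0)=0 .\]
Let $\Phi\in H^1(\Omega)$ be supported in $\{|x|\le 2R\}$, have the same trace as $\phi$, and satisfy $\|\Phi\|_{H^1}\lesssim\|\phi\|_{H^{1/2}(\Gamma)}$. Apply \eqref{Max} to
\[E'=E_\perp+\nabla\Phi+\beta E^0,\qquad H=(ik)^{-1}\curl E_\perp,\]
for which $f_1=ik(\nabla\Phi+\beta E^0)$ and $f_2=\curl(\beta E^0)$. This gives
\[\|\chi E_\perp\|_2+\|\chi H\|_2\lesssim|k|\,\|\phi\|_{H^{1/2}(\Gamma)}+|\omega|^C .\]
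Since $\dv E_\perp=0$, the same bound holds for $\|E_\perp\cdot\nu\|_{H^{-1/2}(\Gamma)}$. The second boundary condition and \eqref{NtD} now yield
\[\|\phi\|_{H^{1/2}(\Gamma)}\lesssim|k|^{2/3}\omega^{-2}\bigl(|k|\,\|\phi\|_{H^{1/2}(\Gamma)}+|\omega|^{C}\bigr).\]
The first term on the right has a coefficient $O(|\omega|^{-1/3})$ and can be absorbed. Hence the Cauchy data of $\phi$ are polynomially bounded, and by Green's representation formula so is $\|\chi\phi\|_{H^1}$. By \eqref{split}, this bounds $\chi\cR\chi$ for every cutoff, with an exponent independent of the cutoff.

For the derivative we use an identity of the type in \cite{Vodev}. Since $\partial_\omega\cR=i\cR^2$ in the upper half plane, \eqref{out} gives
\[\partial_\omega(\chi\cR\chi)=i\chi\cR(2\chi'-\chi'^2)\cR\chi-\chi\cR[\A,\chi'](\partial_\omega\cR_0)[\A,\chi']\cR\chi .\]
This persists for real $\omega$. By interior regularity, $[\A,\chi']\cR\chi$ is polynomially bounded from $\cH$ into any fixed Sobolev space. Both terms are therefore polynomially bounded.
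\end{proof}

\subsection{Localized energy estimates on $\R_+\times\Omega$}
From now on we assume that $\ell\notin\mathcal L$.

\begin{proposition}\label{led}
Let $1/2<\rho<1$. Suppose that $\partial_tV=\A V+F$ on $[0,\tau]$, where $F\in C^\infty([0,\tau];\cH)$ is supported in $\{|x|\le2R\}$, and that $V$ and $F$ vanish near $t=0$. Then for every cutoff $\chi$,
\[\|\la t\ra^\rho\chi(1-\Pi)V\|_{L^2([0,\tau];\cH)}\lesssim\sum_{j\le d_0}\|\la t\ra^\rho\partial_t^jF\|_{L^2([0,\tau];\cH)} .\]
\end{proposition}

\begin{proof}
We may assume that $\chi F=F$. Let $g=1_{[0,\tau]}(1+\partial_t)^{d_0}F$. Extend $F$ to $t>\tau$ as the forward solution of $(1+\partial_t)^{d_0}F=g$, and extend $V$ by the equation. Take Laplace transforms and let $\operatorname{Im}\omega\downarrow0$. We find that the Fourier transform of $\chi(1-\Pi)V$ is $\mathfrak m\hat g$, where
\[\mathfrak m(\omega)=(1-i\omega)^{-d_0}\chi\cR(\omega)(1-\Pi)\chi .\]
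By Lemmas \ref{mero} and \ref{size}, $\mathfrak m$ has no real poles and is holomorphic in $k$ near $\omega=\pm1$. Together with Lemma \ref{high}, this gives $\|\mathfrak m\|\lesssim1$ and $\|\mathfrak m'\|\lesssim1+|\omega^2-1|^{-1/2}$. Consequently
\[\int\frac{\|\mathfrak m(\omega')-\mathfrak m(\omega)\|^2}{|\omega'-\omega|^{1+2\rho}}\,d\omega'\lesssim1+|\omega^2-1|^{1-2\rho}.\]
The right side belongs to $L^1+L^\infty$, and $H^\rho(\R)\subset L^2\cap L^\infty$. The difference quotient definition of the $H^\rho$ norm thus gives $\|\mathfrak m\hat g\|_{H^\rho}\lesssim\|\hat g\|_{H^\rho}$. The claim follows from Plancherel's theorem.
\end{proof}

\section{Decay estimates}

In this section there is no obstacle. We set
\[\|f\|_{a,m}=\|\la x\ra^aZ^{\le m}f\|_{L^2(\R^3)} .\]
The letters $S,T$ denote dyadic numbers $1,2,4,\dots$. Let $I_1=[0,2]$, and let $I_T=[T/2,2T]$ for $T\ge2$. We fix a smooth partition of unity $\sum\psi_T=1$ on $[0,\infty)$, with $\psi_T$ supported in $I_T$ and $\psi_T(t)=\psi(t/T)$ for $T\ge2$.

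\subsection{Estimates for free waves}
Let $\lambda$ range over the four symbols $\pm(1+c_\lambda^2|\xi|^2)^{1/2}$. Here $c_\lambda=c$ for longitudinal waves and $c_\lambda=1$ for transverse waves. If $\pi_\lambda$ is the corresponding Helmholtz projection, then
\[e^{t\A_0}=\sum_\lambda e^{it\lambda(D)}P_\lambda,\qquad P_\lambda=\tfrac12\bigl(1-i\lambda(D)^{-1}\A_0\bigr)\pi_\lambda .\]
These operators commute with $Z$. The symbol of $\la D\ra^{-1}P_\lambda$ is bounded, and its gradient is $O(|\xi|^{-1})$. By Hardy's inequality in $\xi$ and interpolation,
\begin{equation}\label{proj}
\|P_\lambda f\|_{a,m}\lesssim\|f\|_{a,m+1},\qquad 0\le a\le1 .
\end{equation}
We also have
\begin{equation}\label{disp}
\|e^{it\lambda(D)}f\|_\infty\lesssim\la t\ra^{-3/2}\|f\|_{W^{4,1}},\qquad
\|e^{t\A_0}f\|_\infty\lesssim\la t\ra^{-5/4}\|f\|_{W^{6,1}} .
\end{equation}
The first bound is the standard Klein--Gordon dispersive estimate. For the second, it and Bernstein's inequality show that frequencies of size $2^j$ contribute at most $C\la2^j\ra^{-1}\min(2^{3j},\la t\ra^{-3/2})\|f\|_{W^{6,1}}$, and we sum over $j\in\mathbb Z$.

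\begin{lemma}\label{free}
Let $w=e^{it\lambda(D)}f$ and $1/2<a\le1$. Then
\begin{align}
\||x|^{-1}w\|_{L^2_{t,x}}+\|\la x\ra^{-3/4}\nabla w\|_{L^2_{t,x}}&\lesssim\|f\|_{H^1},\label{f1}\\
\||x|^{-1}\nabla w\|_{L^2(I_T\times\R^3)}&\lesssim T^{-1/2}\|f\|_{0,1}+T^{-1}\|f\|_{1,2},\label{f2}\\
\la x\ra|w(t,x)|&\lesssim\la t\ra^{-1/2}\|f\|_{a,5},\label{f3}\\
\|w\|_{L^2(I_T;L^\infty)}&\lesssim T^{-1/4-a/2}\|f\|_{a,4}.\label{f4}
\end{align}
By \eqref{proj}, these also hold for $e^{t\A_0}f$ with one more derivative on the right.
\end{lemma}

\begin{proof}
Recall the estimate $\||x|^{-1}e^{it\Delta}f\|_{L^2_{t,x}}\lesssim\|f\|_2$ of \cite{KY}. By Plancherel's theorem in $t$, replacing $|\xi|^2$ with $\lambda(\xi)$ costs a factor $(|\xi|/|\nabla\lambda|)^{1/2}\lesssim\la\xi\ra^{1/2}$. Plancherel's theorem also gives $\sup_{x_1}\|\partial_1w\|_{L^2_{t,x_2,x_3}}\lesssim\||\xi_1\lambda|^{1/2}\hat f\|_2$, and likewise for $\partial_2,\partial_3$. This proves \eqref{f1}. For $T\ge2$, \eqref{f2} follows from \eqref{f1} and the identity
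\[c_\lambda^2\,tD_jw=e^{it\lambda(D)}\bigl(x_j\lambda(D)f\bigr)-x_j\lambda(D)w .\]
For $T=1$ it follows from \eqref{f1} directly.

Decompose $f=\sum f_S$ smoothly, with $f_S$ supported where $\la x\ra\approx S$, and let $w_S$ be the corresponding waves. By \eqref{disp} and Sobolev embedding,
\begin{equation}\label{fS}
\|w_S(t)\|_\infty\lesssim\min\bigl(1,(S/\la t\ra)^{3/2}\bigr)\|f_S\|_{0,4}.
\end{equation}
Summing gives \eqref{f3} for $|x|\le1$.

For $|x|\ge1$, use polar coordinates $\xi=r\theta$ in the Fourier integral, and let $\vartheta$ be the angle between $\theta$ and $x$. Integrate by parts using
\[|x|r\sin\vartheta\,e^{i|x|r\cos\vartheta}=i\partial_\vartheta e^{i|x|r\cos\vartheta}.\]
The field $\partial_\vartheta$ is a bounded combination of rotations, with coefficients independent of $r$. Hence
\[|x||w_S|\lesssim\sup_{\theta\in\mathbb S^2,\,y\in\R}\ \sum_{|\alpha|\le1}\Bigl|\int_0^\infty e^{i(t\lambda(r)+yr)}\,r\,(\Theta^\alpha\hat f_S)(r\theta)\,dr\Bigr| .\]
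Since $|\lambda''(r)|\approx\la r\ra^{-3}$, van der Corput's lemma on dyadic intervals gives $|\int_\R e^{i(t\lambda(r)+yr)}\la r\ra^{-2}dr|\lesssim\la t\ra^{-1/2}$ uniformly in $y$. Let $H(r)=1_{r>0}\la r\ra^2r(\Theta^\alpha\hat f_S)(r\theta)$, which vanishes at $0$. Each integral above is then bounded by a constant times
\[\la t\ra^{-1/2}\|\hat H\|_{L^1}\lesssim\la t\ra^{-1/2}\|H\|_2^{1/2}\|H'\|_2^{1/2}.\]
Sobolev embedding on $\mathbb S^2$ and Hardy's inequality give $\|H\|_2\lesssim\|f_S\|_{0,5}$ and $\|H'\|_2\lesssim S\|f_S\|_{0,5}$. Summing over $S$ proves \eqref{f3}.

Finally, Sobolev embedding on $\mathbb S^2$ and radial integration from infinity show that
\[\|w\|_\infty^2\lesssim\||x|^{-1}\Theta^{\le2}w\|_2\,\||x|^{-1}\nabla\Theta^{\le2}w\|_2 .\]
If $S\ge T^{1/2}$, then \eqref{f1} and \eqref{f2} give $\|w_S\|_{L^2(I_T;L^\infty)}\lesssim(S/T)^{1/2}\|f_S\|_{0,4}$. If $S\le T^{1/2}$, then \eqref{fS} gives the bound $T^{-1}S^{3/2}\|f_S\|_{0,4}$. Summing proves \eqref{f4}.
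\end{proof}

\subsection{The inhomogeneous equation}
For $F$ supported in $I_T\times\R^3$, define
\[\|F\|_Y=\|F\|_{L^2_{t,x}}+\max_\lambda\sup_{|\sigma|\le1/2}\Bigl\|\int e^{-it(\sigma+\lambda(D))}F(t)\,dt\Bigr\|_2,\]
and $\|F\|_{Y^m}=\|Z^{\le m}F\|_Y$. Writing $f=(1-\Delta)g$ and using both parts of \eqref{f1} gives $\|\la x\ra^{-1}e^{it\lambda(D)}f\|_{L^2_{t,x}}\lesssim\|f\|_2$. By interpolation with the conservation of the $L^2$ norm, and duality,
\begin{equation}\label{Y}
\|F\|_Y\lesssim T^{(1-\theta)/2}\|\la x\ra^\theta F\|_{L^2_{t,x}},\qquad0\le\theta\le1 .
\end{equation}

Let $w$ be defined on $[0,\tau]$. In norms of such functions, time intervals are understood to be intersected with $[0,\tau]$. We write $f_w(t)=e^{-t\A_0}w(t)$ for the profile. For $2\le T\le2\tau$, we set $w_T(t)=w(t)-e^{t\A_0}f_w(T/2)$ and
\[[w]_T=\sup_{t\in I_T}\|w_T(t)\|_{H^1}+\|\la x\ra^{-3/4}\nabla\partial^{\le1}w_T\|_{L^2(I_T\times\R^3)} .\]
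The next result is a version of the transference principle for Bourgain spaces; compare \cite[Lemma 2.9]{Tao}.

\begin{proposition}\label{duh}
Let $1/2<\rho<b<1$ and $m\ge10$. Suppose that $\partial_tw=\A_0w+F$ on $[0,\tau]$, that $w(0)=0$, and that $F=0$ for $|x|\ge R+(1+c)t$. Suppose also that each $\psi_TF$ agrees on $[0,\tau]$ with a function $F_T$, supported in $I_T\times\R^3$, for which $\|F_T\|_{Y^{m+1}}\le T^{-b}$. Then
\[\|f_w(t)\|_{\rho,m}\lesssim1,\quad [w]_T\lesssim T^{-1/2},\quad
\|Z^{\le m-5}w\|_{L^2(I_T;L^\infty)}\lesssim T^{-1/4-\rho/2}.\]
\end{proposition}

\begin{proof}
Let $g_S(s)=e^{-s\A_0}F_S(s)$ and $f^S(t)=\int_0^tg_S\,ds$. Fix $T$, and let $t\in I_T\cap[0,\tau]$. Then $f_w(t)=\sum_{S\le2T}f^S(t)$. By finite speed of propagation, $f^S(t)$ is supported in $\{|x|\le CS\}$.

Let $\hat g_S$ be the Fourier transform in time. If $S\le T/4$, then $f^S(t)=\hat g_S(0)$ is independent of $t$, and $\|f^S\|_{\rho,m}\lesssim S^{\rho-b}$. If $T/2\le S\le2T$, then
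\[f^S(t)=\int_{t-2T}^tg_S\,ds=\int e^{it\sigma}\,\frac{1-e^{-2iT\sigma}}{2\pi i\sigma}\,\hat g_S(\sigma)\,d\sigma .\]
Multiply both sides by a bump function at scale $T$ which equals $1$ on the support of $f^S(t)$. This gives $f^S(t)=\int e^{it\sigma}f_\sigma\,d\sigma$, with $f_\sigma$ supported in $\{|x|\le CT\}$. For $|\sigma|\le1/2$ we use the second part of the $Y$ norm. For $|\sigma|\ge1/2$ we use the first part, with the Schwarz inequality and Plancherel's theorem. We obtain
\[\int\|f_\sigma\|_{0,m}\,d\sigma\lesssim T^{-b}\log(2+T),\qquad\int\|f_\sigma\|_{\rho,m}\,d\sigma\lesssim1 .\]
The three bounds now follow from Minkowski's inequality, \eqref{f1} and \eqref{f4}. For the second, note that the terms with $S\le T/4$ cancel in $w_T$.
\end{proof}

\subsection{Resonant interactions}
Fix a radial $\varphi\in C_0^\infty(\{|x|<2\})$ which equals $1$ on the unit ball. For $L\ge1$, let $J_Lg=\varphi(D/L)(\varphi(x/L)g)$. These operators are uniformly bounded in the norms $\|\cdot\|_{0,m}$, and
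\begin{equation}\label{J}
\begin{gathered}
\|g-J_Lg\|_{0,m}\lesssim L^{-1/2}\|g\|_{1/2,m+1},\\
\|J_Lg\|_{1,m}\lesssim L^{1/2}\|g\|_{1/2,m},\qquad\|J_Lg\|_{W^{m,1}}\lesssim L^{3/2}\|g\|_{0,m}.
\end{gathered}
\end{equation}
For a product of two waves with Schwartz data, \eqref{disp} bounds the $Y$ norm by $T^{-1/2}$. Proposition \ref{duh} requires a little more. We get it by separating the space-time resonances, in the sense of \cite{GMS}, and showing that they occupy a set of small measure.

\begin{lemma}\label{res}
There is a constant $C_*\ge1$ with the following property. Let $T\ge2$ and $1\le L_1,L_2\le L\le T^{1/10}$. For $j=1,2$, let $w_j=\partial^{\alpha_j}e^{it\lambda_j(D)}J_{L_j}g_j$, where $|\alpha_j|\le2$ and $\|g_j\|_2\le1$. Then
\[\|\psi_Tw_1w_2\|_Y\lesssim L^{C_*}T^{-1/2-1/192}.\]
\end{lemma}

\begin{proof}
On $I_T$ we have $\|w_1\|_\infty\lesssim L^CT^{-3/2}$ and $\|w_2\|_2\lesssim L^C$. This controls the first part of the $Y$ norm, and it allows us to assume that $T$ is large.

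Fix an output symbol $\lambda_3$ and $|\sigma|\le1/2$. Write $c_j=c_{\lambda_j}$ and $\hat w_j=e^{it\lambda_j}a_j$. The $a_j$ are supported in $\{|\xi|\le2L\}$ and satisfy $|\partial^\alpha a_j|\lesssim L^{4+|\alpha|}$. We must bound the $L^2_\xi$ norm of
\begin{equation}\label{osc}
\iint\psi(t/T)e^{it\Phi(\xi,\eta)}a_1(\xi-\eta)a_2(\eta)\,d\eta\,dt,
\end{equation}
where $\Phi=\lambda_1(\xi-\eta)+\lambda_2(\eta)-\lambda_3(\xi)-\sigma$.

Put $\mu=T^{-1/4}$. Let $\mathcal S$ be the set of $|\eta|\le2L$ for which some $\xi$ satisfies
\[|\xi-\eta|\le2L,\qquad|\nabla_\eta\Phi|\le2\mu,\qquad|\Phi|\le2\mu .\]
Choose $0\le\varrho\le1$ equal to $1$ on $\mathcal S$, supported within distance $\mu$ of $\mathcal S$, and with $|\partial^\alpha\varrho|\lesssim\mu^{-|\alpha|}$.

The contribution of $(1-\varrho)a_2$ to \eqref{osc} decays faster than any power of $T$. To see this, insert $\varphi(\nabla_\eta\Phi/\mu)$ and its complement. In the first piece $|\Phi|\ge2\mu$, so the $t$ integral is rapidly decreasing in $T\mu$. In the second, each integration by parts in $\eta$ gains $(T\mu^2)^{-1}=T^{-1/2}$.

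The contribution of $\varrho a_2$ is at most
\[CT\sup_{I_T}\|w_1\|_\infty\|\varrho a_2\|_2\lesssim L^CT^{-1/2}|\supp\varrho|^{1/2}.\]
It therefore suffices to prove that $|\supp\varrho|\lesssim L^C\mu^{1/24}$.

Let $\eta\in\supp\varrho$ and $y=\nabla\lambda_2(\eta)$. There is $|\zeta|\le2L$ with
\[|\nabla\lambda_1(\zeta)-y|+|\Phi(\zeta+\eta,\eta)|\lesssim\mu .\]
Each symbol satisfies $\lambda_j^{-2}=1-|\nabla\lambda_j|^2/c_j^2$ and $\xi=\lambda_j(\xi)\nabla\lambda_j(\xi)/c_j^2$. Since $\mu\ll L^{-2}$, it follows that $r=|y|<\min(c_1,c_2)$. Set $\gamma_j=\pm(1-r^2/c_j^2)^{-1/2}$, with the sign of $\lambda_j$. Then $1\le|\gamma_j|\lesssim L$ and
\[(\lambda_2(\eta),\eta)=\gamma_2(1,y/c_2^2),\qquad(\lambda_1(\zeta),\zeta)=\gamma_1(1,y/c_1^2)+O(L^C\mu).\]
Squaring the relation $\lambda_1+\lambda_2-\sigma=\lambda_3+O(\mu)$ shows that
\[p(\gamma_1,\gamma_2,r):=(\gamma_1+\gamma_2-\sigma)^2-1-c_3^2r^2\Bigl(\frac{\gamma_1}{c_1^2}+\frac{\gamma_2}{c_2^2}\Bigr)^2=O(L^C\mu).\]
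The product of the four expressions $p(\pm\gamma_1,\pm\gamma_2,r)$ is a polynomial of degree at most $4$ in each of $\gamma_1^2$, $\gamma_2^2$ and $r^2$. Hence
\[P(r)=(\gamma_1\gamma_2)^{-8}\prod p(\pm\gamma_1,\pm\gamma_2,r)\]
is a polynomial in $r$ of degree at most $24$. For the values of $r$ under consideration, $|P(r)|\lesssim L^C\mu$. On the other hand,
\[P(0)=((2-\sigma)^2-1)((2+\sigma)^2-1)(1-\sigma^2)^2\ge1 .\]
By the Remez inequality \cite{BE}, a polynomial of degree at most $24$ with $|P(0)|\ge1$ satisfies $|\{r\in[0,c_2]:|P(r)|\le s\}|\lesssim s^{1/24}$. Finally, $|\eta|\le3L$, and in this range $|\eta|$ is a function of $r$ with derivative $O(L^3)$. This proves the bound for $|\supp\varrho|$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

The statements about $\Pi$ were proved in Lemmas \ref{mero} and \ref{size}. We prove the existence statements together, part (i) being the case $d=0$.

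The system \eqref{main} is symmetrizable hyperbolic, the boundary is characteristic of constant multiplicity, and the boundary conditions are maximal and conservative. Finite speed of propagation allows us to apply the local theory of \cite{Gues, Secchi} in a bounded domain. Thus small admissible data give a unique smooth solution, which continues as long as a Sobolev norm of sufficiently high fixed order stays small. This solution vanishes for $|x|\ge R+(1+c)(t-1)$.

With $C_*$ and $d_0$ as in Lemmas \ref{res} and \ref{high}, fix $\delta>0$ and integers $m,N_1,N$ so that
\[(56C_*+7)\delta\le\tfrac1{192},\quad m=2d_0+10,\quad N_1\ge3+\frac{2(m+1)}\delta,\quad N=4N_1 ,\]
with $N$ large enough for the local theory. We set $a=\frac12+\delta$ and $\e_1=\e^{2/3}$.

Extend $u$ into $\K$ by applying Stein's extension operator \cite{Stein} to $\beta u$, and call the resulting function on $\R^3$ $\tu$. By \eqref{red},
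\begin{equation}\label{ext}
\partial_t\tu=\A_0\tu+\cN(\tu)+G,\qquad\supp G(t)\subset\K .
\end{equation}
We define
\begin{equation}\label{M}
M(\tau)=\sup_{t\le\tau}\|f_{\tu}(t)\|_{a,10}+\|\la t\ra^aZ^{\le2}\tu\|_{L^2([0,\tau];L^\infty)}+\sup_{2\le T\le2\tau}T^{1/2}[\tu]_T ,
\end{equation}
where an empty supremum is $0$. We call the three terms $I$, $II$ and $III$.

Assume that $\|U(0)\|_{H^N}\lesssim\e$ and $M(\tau)\le\e_1$. Our main task is to show that, for small $\e$,
\begin{equation}\label{goal}
\Pi u(\tau)=0\quad\Longrightarrow\quad M(\tau)\le C\e,
\end{equation}
with $C$ independent of $\tau$.

\medskip
{\bf\em Bounds for the high norms:}
By \eqref{f3} and term $I$,
\begin{equation}\label{ptw}
\la x\ra|Z^{\le2}\tu(t,x)|\lesssim\e_1\la t\ra^{-1/2}.
\end{equation}
Since $a>1/2$, we also have $\int_0^\tau\|Z^{\le1}U\|_\infty\,dt\lesssim II$. Proposition \ref{energy} thus applies and gives
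\begin{equation}\label{HN}
\|U(t)\|_{H^N}\lesssim\e .
\end{equation}
Let $y(t)=\|U(t)\|_{H^{N_1}(\Omega_{2R})}$. By interpolation, $y\lesssim\|U\|_\infty^{3/4}\|U\|_{H^N}^{1/4}$. So \eqref{ptw} and term $II$ yield
\begin{equation}\label{y}
y(t)\lesssim\e_1\la t\ra^{-3/8},\qquad\|y\|_{L^2(I_T)}\lesssim\e_1T^{-1/4}.
\end{equation}
Summing over $T$ and using \eqref{en2}, we obtain
\begin{equation}\label{ZN}
\|\tu(t)\|_{0,N_1}\lesssim\e_1 .
\end{equation}

\medskip
{\bf\em Bound for the nonlinearity:}
We claim that $\psi_T\cN(\tu)$ agrees on $[0,\tau]$ with a function $F_T$, supported in $I_T\times\R^3$, such that
\begin{equation}\label{FT}
\|F_T\|_{Y^{m+1}}\lesssim\e_1^2T^{-1/2-6\delta}.
\end{equation}
For $T=1$ this follows from \eqref{ZN}, and for $T>\max(1,2\tau)$ we take $F_T=0$. So let $2\le T\le2\tau$. For $1\le L\le T$, set
\[w^L(t)=\sum_\lambda e^{it\lambda(D)}J_LP_\lambda f_{\tu}(T/2).\]
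We use terms $I$ and $III$, together with \eqref{proj}, \eqref{disp}, \eqref{f1}, \eqref{f2} and \eqref{J}. On $I_T$, for $1\le L\le K\le T$, they give
\begin{align}
\|\tu-w^L\|_{L^\infty_tH^1_x}+\|\la x\ra^{-3/4}\nabla\partial^{\le1}(\tu-w^L)\|_{L^2_{t,x}}&\lesssim\e_1L^{-1/2},\label{w1}\\
\||x|^{-1}\nabla\partial^{\le1}(w^K-w^L)\|_{L^2_{t,x}}&\lesssim\e_1\bigl((TL)^{-1/2}+T^{-1}K^{1/2}\bigr),\label{w2}\\
\|\partial^{\le2}w^L\|_{L^\infty_{t,x}}&\lesssim\e_1L^{3/2}T^{-3/2}.\label{w3}
\end{align}
Now take $K=T^{7/8}$ and $L=T^{14\delta}$, and write
\[Q(\tu,\tu)=Q(\tu,\tu-w^K)+Q(\tu,w^K-w^L)+Q(\tu-w^{L^4},w^L)+Q(w^{L^4},w^L).\]
Call these terms $Q_1,\dots,Q_4$, and let $Q_5$ be the cubic remainder in \eqref{Q}. Let $F^j=1_{[0,\tau]}\psi_TQ_j$ for $j\ne4$. Since $Q_4$ is defined for all time, we may take $F^4=\psi_TQ_4$. We set $F_T=\sum F^j$.

For $F^1$, use \eqref{Y} with $\theta=1/4$, followed by \eqref{Q}, \eqref{ptw} and \eqref{w1}:
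\[\|F^1\|_Y\lesssim\e_1^2\,T^{3/8}T^{-1/2}K^{-1/2}=\e_1^2T^{-9/16}.\]
For $F^2$, use \eqref{Y} with $\theta=0$, then \eqref{ptw} and \eqref{w2}:
\[\|F^2\|_Y\lesssim\e_1^2\bigl((TL)^{-1/2}+T^{-9/16}\bigr).\]
For $F^3$, use \eqref{Y} with $\theta=0$, then \eqref{w1} and \eqref{w3}:
\[\|F^3\|_Y\lesssim\e_1^2\,T\,L^{-2}L^{3/2}T^{-3/2}=\e_1^2(TL)^{-1/2}.\]
Since $L^4\le T^{1/10}$, Lemma \ref{res} gives
\[\|F^4\|_Y\lesssim\e_1^2L^{4C_*}T^{-1/2-1/192}.\]
Finally, \eqref{Y} with $\theta=1/4$, \eqref{ptw}, term $II$ and \eqref{ZN} give $\|F^5\|_Y\lesssim\e_1^3T^{-5/8}$. By our choice of $\delta$, we conclude that
\[\|F_T\|_Y\lesssim\e_1^2T^{-1/2-7\delta}.\]

On the other hand, \eqref{ZN} implies $\|w^L\|_{0,N_1-1}\lesssim\e_1$ for every $L$. The Leibniz rule and Sobolev embedding thus give $\|F_T\|_{Y^{N_1-3}}\lesssim\e_1^2T$. The fields $Z$ are skew-adjoint, so $\|g\|_{0,j}\lesssim\|g\|_2^{1-j/k}\|g\|_{0,k}^{j/k}$. Applying this to both parts of the $Y$ norm, with $j/k=(m+1)/(N_1-3)\le\delta/2$, proves \eqref{FT}.

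Let $W$ solve
\[\partial_tW=\A_0W+\cN(\tu),\qquad W(0)=\tu(0).\]
We apply Lemma \ref{free} to the free part of $W$, and Proposition \ref{duh} with $\rho=\frac12+5\delta$ to the rest. As $\e_1^2\le\e$, we get
\begin{equation}\label{W}
\begin{gathered}
\|f_W(t)\|_{a,10}\lesssim\e,\qquad[W]_T\lesssim\e T^{-1/2},\\
\|Z^{\le m-5}W\|_{L^2(I_T;L^\infty)}\lesssim\e T^{-1/2-5\delta/2}.
\end{gathered}
\end{equation}

\medskip
{\bf\em Bound for the surface modes:}
The eigenfunctions are integrable, so $\|\Pi\cN(u)\|\lesssim\|U\|_{W^{1,\infty}}^2$. Hence
\begin{equation}\label{modes}
\int_t^\tau\|\Pi\cN(u)\|\,ds\lesssim\la t\ra^{-2a}M(\tau)^2 .
\end{equation}
Up to this point we have not used the hypothesis $\Pi u(\tau)=0$. With it, solving \eqref{red} backward from time $\tau$ gives $\|\Pi u(t)\|\lesssim\e\la t\ra^{-1-2\delta}$.

\medskip
{\bf\em Bound near the obstacle:}
Let $\eta(t)$ be smooth, vanish for $t\le1/2$, and equal $1$ for $t\ge1$. Set $V=\eta u-(1-\beta)W$, which takes values in $\cD$. For $t\le1$, both $u$ and $W$ are supported in $\{|x|\le R\}$. Therefore
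\[\partial_tV=\A V+F,\qquad F=\eta'u+\eta\beta\cN(u)-[\A,\beta]W .\]
Using the equations for $U$ and $W$ to eliminate time derivatives, we find that
\[\sum_{j\le d_0}\|\partial_t^jF(t)\|_\cH\lesssim\e\,1_{[0,1]}(t)+y(t)^2+\|\partial^{\le2d_0+2}W(t)\|_\infty .\]
Let $\rho_1=\frac12+\frac74\delta$. By \eqref{y} and \eqref{W}, the right side is $O(\e)$ in $\la t\ra^{-\rho_1}L^2_t$. Proposition \ref{led} gives the same bound for $\|\chi(1-\Pi)V\|_\cH$. Now
\[\eta u=(1-\Pi)V+\eta\Pi u-\Pi\bigl((1-\beta)W\bigr)+(1-\beta)W .\]
The second term is $O(\e)$ in $\la t\ra^{-\rho_1}L^2_t$ by the previous step. On $\Omega_{2R}$, the energy norms of the last two are $O(\|\partial^{\le1}W\|_\infty)$. Using \eqref{HN} for $t\le1$, we conclude that
\[\|\la t\ra^{\rho_1}U\|_{L^2([0,\tau]\times\Omega_{2R})}\lesssim\e .\]
By \eqref{ext}, $\|G\|_{H^{11}}\lesssim\|U\|_{H^{13}(\Omega_{2R})}$. We interpolate the last display with \eqref{HN}. Since $13/N\le\delta/6$, this gives
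\begin{equation}\label{G}
\|G\|_{L^2(I_T;H^{11})}\lesssim\e T^{-1/2-3\delta/2}.
\end{equation}

\medskip
{\bf\em Bounds for $I$ and $III$:}
The function $\tu-W$ has vanishing data and solves the free equation with forcing $G$. Since $G$ is supported in $\K$, \eqref{G} and \eqref{Y} with $\theta=1$ give
\[\|1_{[0,\tau]}\psi_TG\|_{Y^{11}}\lesssim\e T^{-1/2-3\delta/2}.\]
We apply Proposition \ref{duh} with $\rho=a$ and add \eqref{W}. This shows that $I+III\lesssim\e$.

\medskip
{\bf\em Bound for $II$:}
The contribution of $W$ is $O(\e)$ by \eqref{W}. By \eqref{disp},
\[\la t\ra^a\|Z^{\le2}(\tu-W)(t)\|_\infty\lesssim\int_0^t\frac{\la t\ra^a\la s\ra^{-a}}{\la t-s\ra^{5/4}}\ \la s\ra^a\|G(s)\|_{H^8}\,ds .\]
The kernel is at most $C(\la t-s\ra^{-5/4}+\la t\ra^{a-5/4}\la s\ra^{-a})$. Since $1/2<a<3/4$, it is bounded on $L^2$. Hence \eqref{G} gives $II\lesssim\e$, and \eqref{goal} is proved.

\medskip
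{\bf\em Choice of the data and conclusion:}
The projection $\Pi$ commutes with complex conjugation. Let $\mathcal X$ be the $d$-dimensional real space of real elements of $\Pi\cH$. By Lemma \ref{mero}, there is a space $\mathcal E\subset C_0^\infty(\Omega;\R^6)$ which $\Pi$ maps bijectively onto $\mathcal X$. For $p\in\mathcal X$ with $\|p\|\le\e$, define $e(p)\in\mathcal E$ by $\Pi(u_0+e(p))=p$. The data $u_0+e(p)$ are admissible and of size $O(\e)$. Let $u_p$ be the solution, and let $M_p$ be the quantity \eqref{M}. Note that $M_p(0)\lesssim\e$.

If $M_p(\tau)\le\e_1$, then $u_p$ continues past $\tau$ by \eqref{HN}. As $p'\to p$, the solutions $U_{p'}$ exist on a common interval extending past $\tau$ and converge to $U_p$ in $C_tH^{N-1}$. Indeed, as long as Proposition \ref{energy} applies to $U_{p'}$, this convergence follows from the $L^2$ energy estimate for $U_{p'}-U_p$ and interpolation with \eqref{en1}. The convergence in turn preserves the hypothesis of that proposition. Since supports are bounded on bounded time intervals, $M_p(\tau)$ is therefore jointly continuous near such $(p,\tau)$.

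Fix $\tau_1>0$. Let $\tau(p)$ be the largest $\tau\le\tau_1$ for which
\[M_p(\tau)+\e\tau/\tau_1\le\e_1 .\]
The left side is strictly increasing in $\tau$, so $\tau(p)$ is continuous. Consider the continuous map
\[\Psi(p)=p-e^{-\tau(p)\A}\Pi u_p(\tau(p))=-\int_0^{\tau(p)}e^{-s\A}\Pi\cN(u_p)\,ds .\]
By \eqref{modes}, $\|\Psi(p)\|\le C\e_1^2\le\e$. Brouwer's theorem gives a fixed point $p$, and at this point $\Pi u_p(\tau(p))=0$. When $d=0$, we simply have $p=0$.

Now \eqref{goal} gives $M_p(\tau(p))\le C\e$. For small $\e$, this forces $\tau(p)=\tau_1$. Using \eqref{modes} again, we also get $\|p\|\le C\e^2$.

Let $\tau_1\to\infty$ along a sequence for which the fixed points converge to some $p$. By continuity, $M_p(\tau)\le C\e$ throughout the interval of existence of $u_p$. So $u_p$ is global, and \eqref{concl} follows from \eqref{HN} and term $II$.

Finally, $e^{t\A_0}$ is unitary on $\cH_0$. Thus term $III$ gives
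\[\|f_{\tu}(t)-f_{\tu}(T/2)\|_{\cH_0}\lesssim\e T^{-1/2},\qquad t\in I_T,\ T\ge2 .\]
It follows that $f_{\tu}(t)$ converges in $\cH_0$ to some $f_+$, at the rate $\e\la t\ra^{-1/2}$. The linear solution $e^{t\A_0}f_+$ satisfies \eqref{scat}. \qed

\end{document}
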